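\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\mfp}{\mathfrak{m}^{[p]}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}

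\begin{document}

\title[A Cauchy--Davenport theorem for lists of vectors]{A Cauchy--Davenport theorem for lists of vectors\\ and the list 1-2-3 conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a sharp condition, in terms of the rank function, for a list of vectors to have a coloring or a flow that avoids prescribed values modulo a large prime. We deduce that in characteristic zero a product of linear forms has a monomial with small exponents as soon as the supports of the forms satisfy a Hall condition, whatever the coefficients are. This proves the list 1-2-3 conjecture, shows that the smallest essential cover of the $n$-cube has exactly $\lceil n/2\rceil+1$ hyperplanes, and proves Kahn's permanent conjecture in characteristic zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

In this paper we study when a list of vectors admits a \emph{coloring with forbidden values}. Let $\LL=(g_e)_{e\in E}$ be a finite list in a finitely generated abelian group $G$, and write $\ZZ_q:=\ZZ/q\ZZ$. A homomorphism $\phi:G\to\ZZ_q$ is a \emph{proper coloring} if $\phi(g_e)\neq0$ for every $e$. Br\"and\'en and Moci \cite{BM} showed that proper colorings, and dually nowhere-zero flows, are counted by specializations of a Tutte quasi-polynomial.

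Such formulas do not tell us when the count is positive. For graphs the basic answer is that a sparse graph can be colored greedily. Greedy arguments break down for vectors with many nonzero coordinates, and the usual substitute is the polynomial method \cite{Al}. It requires a nonzero coefficient in a product of linear forms, and the difficulty is to exclude cancellation. Several well-known problems lead to this difficulty. For instance:
\begin{itemize}
\item the \emph{list 1-2-3 conjecture} of Bartnicki, Grytczuk and Niwczyk \cite{BGN}. It asserts that the edges of a graph without isolated edges can be weighted, each from its own set of three real numbers, so that adjacent vertices receive different sums. The case where all sets are $\{1,2,3\}$ was conjectured in \cite{KLT} and proved by Keusch \cite{Ke}. For arbitrary sets, the best result known to us needs five numbers per edge (Zhu \cite{Zh}, following Cao \cite{Ca});
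\item the problem of Linial and Radhakrishnan \cite{LR} on \emph{essential covers}, that is, irredundant covers of $\{0,1\}^n$ by hyperplanes in which every variable occurs. They constructed one with $\lceil n/2\rceil+1$ hyperplanes and proved a lower bound of order $\sqrt n$. After \cite{YY,ABM}, the best lower bound known to us has order $(n/\log n)^{2/3}$ (Sauermann and Xu \cite{SX});
\item \emph{Kahn's permanent conjecture} (see \cite{Yu}), that if $M$ is an invertible $n\times n$ matrix, then $(M\,|\,M)$ has an $n\times n$ submatrix with nonzero permanent;
\item the conjecture of Anholcer et al.\ \cite{An}, that the Alon--Tarsi number of a product of linear forms is at most $2\lceil\delta\rceil+1$, where $\delta$ is the edge density of the hypergraph of supports. Its relevance to the 1-2-3 conjecture is pointed out in \cite{An}.
\end{itemize}
We settle the first two problems, and the last two in characteristic zero.

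Our main result (Theorems \ref{main} and \ref{color}) is a Cauchy--Davenport theorem for an arbitrary list. If $p$ is a sufficiently large prime and the sets $F_e\subsetneq\ZZ_p$ satisfy
$$
\sum_{e\in A}\big(|F_e|+1\big)\le p\rk(A)+1\qquad\text{for all }A\subseteq E,
$$
then some $\phi\in\Hom(G,\ZZ_p)$ has $\phi(g_e)\notin F_e$ for all $e$. The dual statement for flows (Theorem \ref{flow}) contains as a limiting case a recent bound of Jafari \cite{Ja} on circular flows in graphs.

When the sets forbidden for the coordinates are almost all of $\ZZ_p$, the prime disappears from the inequality and we obtain a theorem in characteristic zero (Theorem \ref{hall}). Let $\ell_e$ be linear forms, and let $\supp(A)$ be the set of variables that occur in the forms indexed by $A$. If
$$
\sum_{e\in A}(t_e+1)\le 1+\sum_{j\in\supp(A)}c_j\qquad\text{for all }A\subseteq E,
$$
then $\prod_e\ell_e^{t_e}$ has a monomial in which each $x_j$ has exponent at most $c_j$. The hypothesis does not involve the values of the nonzero coefficients. The four problems above are thereby reduced to counting (Theorems \ref{123}, \ref{cube} and Corollaries \ref{kahn}, \ref{hyper}).

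The proof uses logarithmic forms on the complement of the hyperplane arrangement defined by the list. We combine a vanishing theorem used by Esnault, Schechtman and Viehweg \cite{ESV} with the decomposition theorem of Deligne and Illusie \cite{DI}. The idea of studying Frobenius powers of ideals through twisted logarithmic complexes comes from work of Hara \cite{Ha}. Asymptotic statements of the same kind, with an error $o(p)$, follow from the comparison of $F$-pure and log canonical thresholds \cite{HY} and the computation of the latter for arrangements \cite{Mu}. Our applications need the inequality with no error term.

\bigskip
\section{Lists of linear forms and their reductions}\label{lists}

Let $E$ be a finite set and $\NN:=\{0,1,2,\ldots\}$. For $w\in\RR^E$ and $A\subseteq E$ we set $w(A):=\sum_{e\in A}w_e$, and we denote by $\one_A$ the indicator vector of $A$.

Let $\LL=(\ell_e)_{e\in E}$ be a list of linear forms in $x_1,\ldots,x_n$ over a field. We denote by $W_A$ the span of the forms $\ell_e$ with $e\in A$, and set $\rk(A):=\dim W_A$. A \emph{basis} is a basis $B\subseteq E$ of the matroid with this rank function. For $t\in\NN^E$ we write
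$$
\ell^{\,t}:=\prod_{e\in E}\ell_e^{t_e}.
$$
In characteristic $p>0$ we let $\mfp:=(x_1^p,\ldots,x_n^p)$. This ideal contains the $p$th power of every linear form, so it is unchanged by linear changes of coordinates.

Suppose now that $\LL$ is defined over a field $K$ of characteristic zero. We say that a statement holds for \emph{almost all reductions} of $\LL$ if there is a finitely generated subring $R\subseteq K$, containing the coefficients of the forms, such that the statement holds for the image of $\LL$ under every homomorphism from $R$ to a finite field $k$. The characteristic of $k$ is always denoted by $p$. Such homomorphisms exist, because the quotient of $R$ by any maximal ideal is finite.

The ring $R$ may always be enlarged. Hence finitely many statements that hold for almost all reductions do so simultaneously. For almost all reductions the rank function is unchanged, $p$ exceeds any given bound, and any given linear change of coordinates over $K$ reduces to one over $k$. If $K=\QQ$, then $R=\ZZ[1/m]$ for some $m$, and almost all reductions include the reductions modulo all sufficiently large primes.

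We call $w\in\NN^E$ \emph{$p$-sparse} if $w(A)\le p\rk(A)$ for all $A\subseteq E$, and \emph{$p$-full} if in addition $w(E)=p\rk(E)$. The following facts are due to Edmonds \cite{Ed}.

\begin{lemma}\label{greedy}
\begin{itemize}
\item[\emph{i)}] For every $p$-sparse $w$ there is a $p$-full $\widetilde w\ge w$.
\item[\emph{ii)}] If $w$ is $p$-full and $v\in\RR^E$, then $\sum_e w_ev_e\le p\,v(B)$ for some basis $B$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\widetilde w\ge w$ be a maximal $p$-sparse vector. Every element lies in a set $A$ with $\widetilde w(A)=p\rk(A)$. By submodularity these sets are closed under unions, so $E$ is one of them.

For the second part, let $E=\{1,\ldots,m\}$ with $v_1\ge\cdots\ge v_m$, and put $E_i:=\{1,\ldots,i\}$. Choose a basis $B$ with $|B\cap E_i|=\rk(E_i)$ for all $i$. Then
\begin{align*}
\sum_e w_ev_e&=v_m\,w(E)+\sum_{i<m}(v_i-v_{i+1})\,w(E_i)\\
&\le p\,v_m|B|+p\sum_{i<m}(v_i-v_{i+1})\,|B\cap E_i|=p\,v(B).\qedhere
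\end{align*}
\end{proof}

We pass from monomials to colorings by the Combinatorial Nullstellensatz \cite{Al}.

\begin{theorem}[Alon]\label{CN}
Let $f$ be a polynomial over a field, and suppose that a monomial $x_1^{a_1}\cdots x_n^{a_n}$ of degree $\deg f$ has nonzero coefficient in $f$. If $S_1,\ldots,S_n$ are subsets of the field with $|S_j|>a_j$, then $f$ is nonzero at some point of $S_1\times\cdots\times S_n$.
\end{theorem}

\bigskip
\section{Logarithmic forms}\label{logsec}

Let $X$ be a smooth projective variety of dimension $n$ over a field, let $D=\sum_aD_a$ be a divisor with simple normal crossings, and let $U:=X\setminus D$. We call $(X,D)$ a \emph{good compactification} of $U$. If $h$ is an invertible function on $U$, then $dh/h$ is a global section of $\Omega^1(\log D)$. For a divisor $C=\sum_ac_aD_a$ with $c_a\in\ZZ$ we set
$$
\Omega^i_C:=\Omega^i(\log D)\otimes\OO_X(-C).
$$
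We regard these as sheaves of rational forms that are regular on $U$. They form a complex $\Omega^\bullet_C$ under the exterior derivative.

We need two known theorems. The first concerns arrangements, see \cite{ESV}. For a basis $B$, taken in any order, let
$$
\omega_B:=\bigwedge_{e\in B}\frac{d\ell_e}{\ell_e}.
$$

\begin{theorem}[Brieskorn, Deligne]\label{BD}
Let $\LL$ be a list of nonzero linear forms of rank $n$ in $n$ variables over a subfield of $\CC$. Let $U\subset\mathbb A^n$ be the complement of the hyperplanes $\ell_e=0$, and let $(X,D)$ be a good compactification of $U$. Then
\begin{equation}\label{vanish}
H^j\big(X,\Omega^i(\log D)\big)=0\qquad\text{for all }i\ge0\text{ and }j>0,
\end{equation}
and $H^0(X,\Omega^n(\log D))$ is spanned by the forms $\omega_B$.
\end{theorem}

To see how this follows from the original sources, extend scalars to $\CC$. By \cite{De}, the dimensions of the spaces $H^j(X,\Omega^i(\log D))$ with $i+j=m$ add up to $\dim H^m(U,\CC)$. By \cite{Br}, the products of $m$ forms $d\ell_e/\ell_e$ span $H^m(U,\CC)$. These products lie in $H^0(X,\Omega^m(\log D))$, so they account for the whole sum.

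The second theorem is the logarithmic decomposition theorem, see \cite[Section 4.2]{DI} and \cite[Sections 9 and 10]{EV}. Since the ground field is perfect, we may state it with the absolute Frobenius morphism $\Fr:X\to X$. Recall that the inverse Cartier operator is an $\OO_X$-linear isomorphism
$$
\mathsf C^{-1}:\Omega^i(\log D)\longrightarrow\cH^i\big(\Fr_*\Omega^\bullet(\log D)\big),
$$
which sends $h\,dz_1\wedge\cdots\wedge dz_i$ to the class of $h^p(z_1\cdots z_i)^{p-1}dz_1\wedge\cdots\wedge dz_i$.

\begin{theorem}[Deligne--Illusie]\label{DI}
Let $(X,D)$ be a good compactification over a perfect field $k$ of characteristic $p>n$. Suppose that $(X,D)$ lifts to a smooth scheme with a relative simple normal crossings divisor over the ring $W_2(k)$ of Witt vectors of length two. Then there is an isomorphism
$$
\bigoplus_i\Omega^i(\log D)[-i]\;\cong\;\Fr_*\Omega^\bullet(\log D)
$$
in the derived category of $\OO_X$-modules that induces $\mathsf C^{-1}$ on cohomology sheaves.
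\end{theorem}

The next lemma is also standard, compare \cite{EV,Ha}.

\begin{lemma}\label{euler}
If $c_a$ is nonzero in the ground field, then the inclusion $\Omega^\bullet_{C+D_a}\subseteq\Omega^\bullet_C$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The quotient complex is supported on $D_a$. Near a point of $D_a$ choose \'etale coordinates in which $D$ is a union of coordinate hyperplanes and $D_a=\{z=0\}$, and let $\theta:=z\,\partial/\partial z$. The contraction $\iota_\theta$ preserves both complexes. The Lie derivative $d\iota_\theta+\iota_\theta d$ kills the standard basis of logarithmic forms and the other coordinates, maps $\OO_X$ into $z\OO_X$, and multiplies $z^{c_a}$ by $c_a$. Hence it acts on the quotient as multiplication by $c_a$. This map is invertible and null-homotopic, so the quotient is acyclic.
\end{proof}

We now put these facts together.

\begin{lemma}\label{key}
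Let $(X,D)$ be as in Theorem \ref{DI}. Assume that $U$ is affine and that \eqref{vanish} holds. Let $\Phi$ be an invertible function on $U$, write $\dv\Phi=\sum_ab_aD_a$, and let $N:=\sum_a\lceil b_a/p\rceil D_a$. Then for every $\eta\in H^0(X,\Omega^n_N)$ there is $\omega\in H^0(X,\Omega^n(\log D))$ such that
$$
[\Phi\,\omega]=\mathsf C^{-1}(\eta|_U)\qquad\text{in }H^n_{\mathrm{dR}}(U).
$$
\end{lemma}

\begin{proof}
The complex $\Fr_*\Omega^\bullet_U$ is $\OO_U$-linear with coherent terms, and $U$ is affine. Hence $H^n_{\mathrm{dR}}(U)$ is the space of sections of its $n$th cohomology sheaf, and it is also the space of $n$-forms on $U$ modulo exact ones.

Since $d$ commutes with multiplication by $p$th powers, the projection formula gives an identity of complexes
$$
\Fr_*\Omega^\bullet_{pN}=\Fr_*\Omega^\bullet(\log D)\otimes\OO_X(-N).
$$
By Theorem \ref{DI} this complex is isomorphic to $\bigoplus_i\Omega^i_N[-i]$. Therefore the natural map
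$$
\HH^n(X,\Omega^\bullet_{pN})\longrightarrow H^0\big(X,\cH^n(\Fr_*\Omega^\bullet_{pN})\big)\cong H^0(X,\Omega^n_N)
$$
is surjective. Let $\xi$ be a preimage of $\eta$. The restriction of $\xi$ to $U$ is $\mathsf C^{-1}(\eta|_U)$.

No integer $c$ with $b_a\le c<p\lceil b_a/p\rceil$ is divisible by $p$. By Lemma \ref{euler}, the inclusion
$$
\Omega^\bullet_{pN}\subseteq\Omega^\bullet_{\dv\Phi}=\Phi\cdot\Omega^\bullet(\log D)
$$
is thus a quasi-isomorphism, and it is the identity over $U$. The terms of the larger complex are isomorphic to the sheaves $\Omega^i(\log D)$. By \eqref{vanish} its hypercohomology is computed by global sections. The image of $\xi$ is therefore represented by a form $\Phi\,\omega$ with $\omega\in H^0(X,\Omega^n(\log D))$, and the lemma follows by restricting to $U$.
\end{proof}

\bigskip
\section{Products of linear forms modulo $p$th powers}\label{mainsec}

Let $\LL$ be a list of nonzero linear forms of rank $n$ in $n$ variables over a field of characteristic $p$, and let $w$ be $p$-full with all $w_e\ge1$. For each basis $B$ the polynomial $\ell^{\,w-\one_B}$ is homogeneous of degree $(p-1)n$. We set
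$$
I_w(B):=\text{the coefficient of }(x_1\cdots x_n)^{p-1}\text{ in }\ell^{\,w-\one_B}.
$$
A single such coefficient may well vanish. We show that they do not all vanish.

\begin{proposition}\label{somebasis}
Let $\LL$ be a list of nonzero linear forms of rank $n\ge1$ in $n$ variables over a field $K$ of characteristic zero. For almost all reductions of $\LL$ the following holds: for every $p$-full $w$ with all $w_e\ge1$, there is a basis $B$ with $I_w(B)\neq0$.
\end{proposition}

\begin{proof}
We may assume that $K$ is finitely generated over $\QQ$, and hence a subfield of $\CC$. By resolution of singularities the complement $U$ of the hyperplanes $\ell_e=0$ has a good compactification $(X,D)$ over $K$. Write
\begin{equation}\label{divl}
\dv\ell_e=\sum_av_{a,e}D_a .
\end{equation}

Spread out these data over a finitely generated ring $R$ with fraction field $K$. After inverting a nonzero element of $R$ we may assume that:
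\begin{itemize}
\item $R$ is smooth over $\ZZ$, and $n!$ and the nonzero minors of $\LL$ are units;
\item $X_R$ is smooth and projective over $R$, the divisor $D_R$ has relative simple normal crossings, $X_R\setminus D_R$ is the complement of the hyperplanes in $\mathbb A^n_R$, and \eqref{divl} holds on $X_R$;
\item the modules $H^j(X_R,\Omega^i_{X_R/R}(\log D_R))$ vanish for $j>0$, and the one with $i=n$ and $j=0$ is generated by the forms $\omega_B$.
\end{itemize}
The last item is possible by Theorem \ref{BD}, since the modules are finitely generated. The sheaves involved are flat over $R$ and have no higher cohomology, so their cohomology commutes with base change. Notice that $R$ does not depend on $w$.

Fix a homomorphism from $R$ to a finite field $k$, and work from now on over $k$. The conclusions of Theorem \ref{BD} remain true, and $p>n$. By smoothness the homomorphism lifts to $W_2(k)$, and so does $(X,D)$. Hence Lemma \ref{key} applies. We take $\Phi:=\ell^{\,w}$, so that $b_a=\sum_ew_ev_{a,e}$.

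We claim that $dx:=dx_1\wedge\cdots\wedge dx_n$ is a section of $\Omega^n_N$. This sheaf is invertible and $dx$ is regular on $U$, so it suffices to check the claim along each $D_a$. For every basis $B$ we have
\begin{equation}\label{dx}
\ell^{\,\one_B}\,\omega_B=\det(B)\,dx,
\end{equation}
where $\det(B)\neq0$ is the determinant of the forms in $B$. By Lemma \ref{greedy} we can choose $B$ so that $\sum_{e\in B}v_{a,e}\ge b_a/p$. The left-hand side is an integer, so $\ell^{\,\one_B}$ has order at least $\lceil b_a/p\rceil$ along $D_a$. As $\omega_B$ is a logarithmic form, the claim follows.

Apply Lemma \ref{key} to $\eta=dx$, and write the resulting form as $\omega=\sum_B\gamma_B\,\omega_B$ with $\gamma_B\in k$. By \eqref{dx} the form $f\,dx$ is exact on $U$, where
$$
f:=\sum_B\gamma_B\det(B)\,\ell^{\,w-\one_B}-(x_1\cdots x_n)^{p-1}.
$$
Let $h$ be a power of $\prod_e\ell_e$ that clears the denominators of a primitive of $f\,dx$. Then $h^pf$ is a sum of partial derivatives of polynomials. Hence it has no monomial all of whose exponents are congruent to $-1$ modulo $p$. On the other hand $f$ is homogeneous of degree $(p-1)n$, so the sum of such terms in $h^pf$ equals $\lambda\,h^p(x_1\cdots x_n)^{p-1}$, where $\lambda$ is the coefficient of $(x_1\cdots x_n)^{p-1}$ in $f$. Thus $\lambda=0$, that is,
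\[
\sum_B\gamma_B\det(B)\,I_w(B)=1.\qedhere
\]
\end{proof}

The basis can be chosen to miss a given element. This accounts for the additive constant in our inequalities.

\begin{lemma}\label{exchange}
Let $e\in E$ be such that $p\nmid w_e$. If $I_w(B)\neq0$ for some basis $B$, then this holds for some basis that does not contain $e$.
\end{lemma}

\begin{proof}
Suppose that $e\in B$ and let $A:=B\setminus\{e\}$. Let $\partial$ be the derivation with constant coefficients such that $\partial\ell_e=1$ and $\partial\ell_f=0$ for $f\in A$. Then $\partial\ell_f\ne0$ if and only if $A\cup\{f\}$ is a basis. The coefficient of $(x_1\cdots x_n)^{p-1}$ in the derivative $\partial(\ell^{\,w-\one_A})$ is zero, so
$$
\sum_{f\,:\,\partial\ell_f\neq0}w_f\,(\partial\ell_f)\,I_w(A\cup\{f\})=0 .
$$
The term $f=e$ is nonzero, and hence so is another term.
\end{proof}

\begin{theorem}\label{main}
Let $\LL=(\ell_e)_{e\in E}$ be a list of linear forms over a field of characteristic zero. For almost all reductions of $\LL$ the following holds: if $t\in\{0,\ldots,p-1\}^E$ satisfies
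\begin{equation}\label{cond}
\sum_{e\in A}(t_e+1)\le p\rk(A)+1\qquad\text{for all }A\subseteq E,
\end{equation}
then $\ell^{\,t}\notin\mfp$.
\end{theorem}

\begin{proof}
For each pair of disjoint sets $A,A'\subseteq E$ fix a system of linear coordinates that starts with a basis $y$ of $W_A$, followed by forms $z$ that complete $y$ to a basis of $W_{A\cup A'}$. The forms $\ell_e(0,z)$ with $e\in A'$ span the linear forms in $z$. If $A'\ne\emptyset$ and none of these forms is zero, Proposition \ref{somebasis} applies to them. There are finitely many pairs, so we may consider only reductions that preserve the rank function and all these coordinate systems, and for which the conclusion of the proposition holds for all these lists.

Let $t$ be given. Discarding elements, we may assume that all $t_e\ge1$. Then no $\ell_e$ is zero, by \eqref{cond}. Let $w:=t+\one_E$. If $w$ is $p$-sparse, let $A:=\emptyset$. Otherwise let $A$ be a minimal set with $w(A)=p\rk(A)+1$. Put $A':=E\setminus A$, and define
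$$
P(y):=\prod_{e\in A}\ell_e(y)^{t_e},\qquad Q(z):=\prod_{e\in A'}\ell_e(0,z)^{t_e}.
$$
The product $P(y)Q(z)$ is the part of $\ell^{\,t}$ of degree $t(A)$ in the variables $y$. Since $\mfp$ is a monomial ideal and $P$, $Q$ have no variable in common, it suffices to prove that neither of them lies in $\mfp$. This is clear for an empty product.

Suppose that $A'\neq\emptyset$. For both choices of $A$ we have
$$
w(S)\le p\big(\rk(A\cup S)-\rk(A)\big)\qquad\text{for all }S\subseteq A'.
$$
Thus the forms $\ell_e(0,z)$ with $e\in A'$ are nonzero, and the restriction of $w$ is $p$-sparse for this list. Enlarge it to a $p$-full vector $\widetilde w$ by Lemma \ref{greedy}. Proposition \ref{somebasis} gives a basis $B$ of this list with $I_{\widetilde w}(B)\neq0$. As $t\le\widetilde w-\one_B$ on $A'$, a multiple of $Q$ lies outside $\mfp$, and so does $Q$.

Suppose that $A\neq\emptyset$, and choose $e\in A$. By the minimality of $A$, the restriction $w'$ of $w-\one_{\{e\}}$ to $A$ is $p$-full for the list $(\ell_f)_{f\in A}$. Its entries are positive, and $w'_e=t_e$ is not divisible by $p$. By Proposition \ref{somebasis} and Lemma \ref{exchange} this list has a basis $B$ with $e\notin B$ and $I_{w'}(B)\ne0$. As $t\le w'-\one_B$ on $A$, we conclude that $P\notin\mfp$.
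\end{proof}

\bigskip
\section{Colorings and flows with forbidden values}\label{colorsec}

In this section $\LL=(g_e)_{e\in E}$ is a list in a finitely generated abelian group $G$, and $\rk(A)$ is the rank of the subgroup generated by the $g_e$ with $e\in A$. Identify the quotient of $G$ by its torsion subgroup $G_t$ with $\ZZ^n$. Let $M$ be the matrix whose columns are the images of the $g_e$.

\begin{theorem}\label{color}
For every sufficiently large prime $p$, depending only on $\LL$, the following holds. If the sets $F_e\subsetneq\ZZ_p$ satisfy
$$
\sum_{e\in A}\big(|F_e|+1\big)\le p\rk(A)+1\qquad\text{for all }A\subseteq E,
$$
then there is $\phi\in\Hom(G,\ZZ_p)$ such that $\phi(g_e)\notin F_e$ for all $e\in E$.
\end{theorem}

\begin{proof}
Let $\ell_e$ be the linear form whose coefficients are column $e$ of $M$. By Theorem \ref{main} with $t_e=|F_e|$, the polynomial $\prod_e\prod_{a\in F_e}(\ell_e-a)$ over $\ZZ_p$ has a monomial of top degree with all exponents less than $p$. By Theorem \ref{CN} it is nonzero at some point of $\ZZ_p^n=\Hom(G/G_t,\ZZ_p)$.
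\end{proof}

\begin{example}
Let $\LL=((1,0),(0,1),(1,1))$, and let $S,T\subseteq\ZZ_p$ be nonempty with $S+T\neq\ZZ_p$. No coloring avoids the sets $\ZZ_p\setminus S$, $\ZZ_p\setminus T$ and $S+T$. The hypothesis of Theorem \ref{color} can only fail for $A=E$, and its failure reads
$$
|S+T|\ge|S|+|T|-1 .
$$
This is the Cauchy--Davenport inequality. Arithmetic progressions show that $p\rk(A)+1$ cannot be replaced by $p\rk(A)+2$.
\end{example}

\begin{example}
Let $\LL$ be the list of the complete graph on $m\ge3$ vertices, and let every $F_e$ be $\{1-s,\ldots,s-1\}$, where $1\le s<p/2$. A coloring consists of $m$ points of $\ZZ_p$ at mutual cyclic distance at least $s$, so it exists if and only if $ms\le p$. The hypothesis of Theorem \ref{color} is equivalent to the same inequality.
\end{example}

Following \cite{BM}, an \emph{$(\LL,p)$-flow} is a map $\phi:E\to\ZZ_p$ such that $\sum_e\phi(e)g_e=0$ in $G/pG$.

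\begin{theorem}\label{flow}
For every sufficiently large prime $p$, depending only on $\LL$, the following holds. If the nonempty sets $S_e\subseteq\ZZ_p$ satisfy
$$
\sum_{e\in A}\big(|S_e|-1\big)\ge p\big(\rk(E)-\rk(E\setminus A)\big)-1\qquad\text{for all }A\subseteq E,
$$
then there is an $(\LL,p)$-flow $\phi$ such that $\phi(e)\in S_e$ for all $e\in E$.
\end{theorem}

\begin{proof}
Let $G^*$ be the quotient of $\ZZ^E$ by the subgroup generated by the rows of $M$, and let $\LL^*$ be the list of images of the standard basis vectors. Its rank function is $\rk^*(A)=|A|-\rk(E)+\rk(E\setminus A)$. If $p\nmid|G_t|$, then the $(\LL,p)$-flows are the elements of $\Hom(G^*,\ZZ_p)$. Apply Theorem \ref{color} to $\LL^*$ and $F_e:=\ZZ_p\setminus S_e$.
\end{proof}

\begin{example}
Let $\LL$ come from a connected graph whose fractional packing number of spanning trees is $\tau>1$. Then $|A|\ge\tau(\rk(E)-\rk(E\setminus A))$ for all $A$, so Theorem \ref{flow} applies to arbitrary sets of size at least $p/\tau+1$. Take intervals around $p/2$ and let $p\to\infty$. We get a flow in $\RR/\ZZ$ whose values are at distance at least $(\tau-1)/(2\tau)$ from zero. This is the bound $2+2/(\tau-1)$ for the circular flow number proved by Jafari \cite{Ja}; see also Naserasr \cite{Na}.
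\end{example}

\bigskip
\section{A Hall condition for nonzero coefficients}\label{hallsec}

From now on $K$ is a field of characteristic zero. For a list $(\ell_e)_{e\in E}$ of linear forms in $x_1,\ldots,x_n$ over $K$ and $A\subseteq E$, let $\supp(A)$ be the set of indices $j$ such that $x_j$ has nonzero coefficient in some $\ell_e$ with $e\in A$.

\begin{theorem}\label{hall}
Let $t\in\NN^E$ and $c\in\NN^n$ satisfy
\begin{equation}\label{hallcond}
\sum_{e\in A}(t_e+1)\le1+c\big(\supp(A)\big)\qquad\text{for all }A\subseteq E .
\end{equation}
Then some monomial $x_1^{a_1}\cdots x_n^{a_n}$ with $a_j\le c_j$ for all $j$ has nonzero coefficient in $\ell^{\,t}$.
\end{theorem}

\begin{proof}
Append the forms $x_1,\ldots,x_n$ to the list. Choose a reduction of the longer list for which Theorem \ref{main} holds, with $p$ larger than $t(E)+|E|$ and than every $c_j$. Give $x_j$ the exponent $p-1-c_j$.

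A sublist is given by $A\subseteq E$ and $J\subseteq\{1,\ldots,n\}$. For this sublist the left-hand side of \eqref{cond} is
$$
p|J|+\sum_{e\in A}(t_e+1)-c(J).
$$
If the rank of the sublist exceeds $|J|$, then \eqref{cond} holds by the choice of $p$. Otherwise the rank is $|J|$ and $\supp(A)\subseteq J$, so \eqref{cond} follows from \eqref{hallcond}. Hence
$$
\ell^{\,t}\,\prod_jx_j^{\,p-1-c_j}\notin\mfp .
$$
This says that some monomial with $a_j\le c_j$ for all $j$ has a coefficient in $\ell^{\,t}$ whose reduction is nonzero. That coefficient is then nonzero in $K$.
\end{proof}

Applying Theorem \ref{CN} to $\prod_e\prod_{a\in F_e}(\ell_e-a)$, we obtain the following.

\begin{corollary}\label{avoid}
Let $F_e\subset K$ be finite sets, and let $S_1,\ldots,S_n\subset K$ be finite and nonempty. If
$$
\sum_{e\in A}\big(|F_e|+1\big)\le1+\sum_{j\in\supp(A)}\big(|S_j|-1\big)\qquad\text{for all }A\subseteq E,
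$$
then there is $x\in S_1\times\cdots\times S_n$ such that $\ell_e(x)\notin F_e$ for all $e\in E$.
\end{corollary}

For a nonempty list of nonzero forms, the \emph{edge density} $\delta$ is the maximum of $|A|/|\supp(A)|$ over the nonempty sets $A\subseteq E$. The \emph{Alon--Tarsi number} of a nonzero homogeneous polynomial is the least $m$ such that it has a monomial with all exponents less than $m$. The next corollary proves the conjecture of \cite{An} in characteristic zero. It also gives a positivity criterion, for all moduli $q$, for the chromatic quasi-polynomial $\chi_\LL(q)$ of \cite{BM}, which counts proper colorings.

\begin{corollary}\label{hyper}
The Alon--Tarsi number of $\prod_e\ell_e$ is at most $\lceil2\delta\rceil+1$. If the coefficient vectors form a list $\LL=(g_e)_{e\in E}$ in $\ZZ^n$, then $\chi_\LL(q)>0$ for every integer $q>\lceil\delta\rceil\max_e\|g_e\|_1$.
\end{corollary}

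\begin{proof}
For the first statement take $t_e=1$ and $c_j=\lceil2\delta\rceil$ in Theorem \ref{hall}. For the second, Corollary \ref{avoid} gives $x\in\ZZ^n$ with all $|x_j|\le\lceil\delta\rceil$ and all $\ell_e(x)\neq0$. Since $|\ell_e(x)|<q$, this is a proper coloring modulo $q$.
\end{proof}

\begin{corollary}\label{kahn}
Consider a matrix with $m$ rows over $K$. Suppose that, for every $r\ge1$, any $r$ rows have nonzero entries in at least $2r-1$ columns altogether. Then some $m\times m$ submatrix has nonzero permanent. In particular this holds for $(M_1\,|\,M_2)$ whenever $M_1$ and $M_2$ are invertible $m\times m$ matrices.
\end{corollary}

\begin{proof}
Regard the rows as linear forms and apply Theorem \ref{hall} with all $t_e$ and $c_j$ equal to $1$. The coefficient of a squarefree monomial of degree $m$ in the product of the rows is the permanent of the corresponding submatrix. In an invertible matrix any $r$ rows meet at least $r$ columns, which gives the last statement.
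\end{proof}

\begin{remark}
Theorem \ref{hall} is false in characteristic $p$, as one sees from the $p$th power of a form with large support. We do not know whether the conclusion of Theorem \ref{main} holds for \emph{every} list over a field of characteristic $p$. This would imply the Alon--Jaeger--Tarsi conjecture \cite{AT}, proved for large primes by Nagy and Pach \cite{NP}, and the conjecture of \cite{ALM} that any $p$ bases of $\ZZ_p^n$ form an additive basis. Our proof needs a good compactification that lifts to $W_2(k)$ and has dimension less than $p$. So it does not reach these statements, nor Kahn's conjecture over a fixed finite field.
\end{remark}

\bigskip
\section{Weightings and orientations of graphs}\label{graphsec}

Let $\Gamma=(V,E)$ be a finite simple graph. For $x\in K^E$ and $u\in V$, let $s_u(x)$ be the sum of $x_f$ over the edges $f$ at $u$. For each edge $e=uv$ choose an order of its ends and set
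$$
\ell_e:=s_u-s_v .
$$
The support of $\ell_e$ consists of the edges that share exactly one vertex with $e$.

\begin{lemma}\label{line}
Let $\Gamma$ be connected and let $A\subseteq E$. Then $|\supp(A)|\ge|A|$, unless $\Gamma$ is a tree and $A$ is a perfect matching.
\end{lemma}

\begin{proof}
If $A$ is a perfect matching, then $\supp(A)=E\setminus A$. If $\Gamma$ is not a tree, then $|E|\ge|V|=2|A|$, and we are done.

Suppose that $A$ is not a perfect matching. Let $A_0$ be the set of edges of $A$ that meet no other edge of $A$. Then $A\setminus A_0\subseteq\supp(A)$, and $\supp(A_0)$ is disjoint from $A$. So it suffices to show that $|\supp(A_0)|\ge|A_0|$. The matching $A_0$ misses some vertex $r$. Contract its edges, and take a spanning tree of the resulting graph, rooted at $r$. Each contracted edge has become a vertex different from $r$. The tree edges joining these vertices to their parents are distinct elements of $\supp(A_0)$.
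\end{proof}

\begin{theorem}\label{123}
Let $\Gamma$ be a finite simple graph with no isolated edge. Let $S_e\subset K$ be a set of three elements for each edge $e$, and let $b_u\in K$ for each vertex $u$. Then there is $x\in\prod_eS_e$ such that
$$
b_u+s_u(x)\neq b_v+s_v(x)\qquad\text{for every edge }uv .
$$
\end{theorem}

\begin{proof}
We may assume that $\Gamma$ is connected and has at least two edges. By Theorem \ref{CN} it suffices to show that $\prod_e\ell_e$ has a monomial with all exponents at most $2$. If $\Gamma$ is not a tree with a perfect matching, this follows from Lemma \ref{line} and Theorem \ref{hall}, with all $t_e=1$ and all $c_f=2$.

Suppose that $\Gamma$ is a tree with a perfect matching. Let $u$ be an end of a longest path, and let $v$ be its neighbor. No vertex is adjacent to two leaves, so $v$ has degree $2$. Let $e_0=uv$, and let $f_0$ be the other edge at $v$. Then $\ell_{e_0}=\pm x_{f_0}$. Set $c_{f_0}=1$ and $c_f=2$ for $f\ne f_0$. A set $A\subseteq E\setminus\{e_0\}$ misses $u$, so by Lemma \ref{line}
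$$
2|A|\le2|\supp(A)|\le1+c\big(\supp(A)\big).
$$
By Theorem \ref{hall}, the product $\prod_{e\neq e_0}\ell_e$ has a monomial whose exponents are bounded by $c$. Multiplying by $\ell_{e_0}$ gives the required monomial.
\end{proof}

With $K=\RR$ and $b=0$ this is the list 1-2-3 conjecture, and with all $S_e=\{1,2,3\}$ it gives a new proof of Keusch's theorem. For general $b$ it is the conjecture of Wong and Zhu \cite{WZ} that every graph with no isolated edge is \emph{$(1,3)$-choosable}. The triangle shows that sets of two elements do not suffice.

We give two further consequences of Corollary \ref{avoid}. In an \emph{additive coloring} one labels the vertices so that the sums of the labels over the neighborhoods of adjacent vertices are different. It was shown in \cite{Ba} that the labels $1,\ldots,468$ suffice for planar graphs.

\begin{corollary}
If every subgraph of $\Gamma$ has average degree at most the integer $d$, then $\Gamma$ has an additive coloring from arbitrary sets of $d+1$ labels in $K$. In particular seven labels suffice for planar graphs.
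\end{corollary}

\begin{proof}
The variables are now indexed by the vertices. The difference of the neighborhood sums of two adjacent vertices involves both of them. So $\supp(A)$ contains the ends of all edges in $A$, and $2|A|\le d\,|\supp(A)|$.
\end{proof}

Akbari et al.\ \cite{Ak} conjectured that if a set $F_v$ of at most $(\deg(v)-1)/2$ integers is given at each vertex, then some orientation has no outdegree in the corresponding set. Bradshaw et al.\ \cite{BC} proved this with the bound $\lfloor\deg(v)/3\rfloor-1$, and asymptotically with the factor $\sqrt2-1$ in place of $1/3$.

\begin{corollary}
If $|F_v|\le\deg(v)/2-1$ for all $v\in V$, then $\Gamma$ has an orientation in which no vertex $v$ has outdegree in $F_v$. In particular the conjecture of \cite{Ak} holds when all degrees are even.
\end{corollary}

\begin{proof}
Encode the orientations by the points of $\{0,1\}^E$. The outdegree of $v$ is a constant plus a linear form whose support is the set of edges at $v$. For $A\subseteq V$ we have
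\[
\sum_{v\in A}\big(|F_v|+1\big)\le\frac12\sum_{v\in A}\deg(v)\le|\supp(A)| .\qedhere
\]
\end{proof}

\bigskip
\section{Essential covers}\label{coversec}

Let $S_1,\ldots,S_n\subset K$ be finite nonempty sets. A family of affine hyperplanes $\ell_e(x)=b_e$, where $e\in E$, is an \emph{essential cover} of the grid $S_1\times\cdots\times S_n$ if it covers the grid, no proper subfamily does, and $\supp(E)=\{1,\ldots,n\}$.

\begin{theorem}\label{cube}
Every essential cover of $S_1\times\cdots\times S_n$ satisfies
$$
|E|\ge1+\frac12\sum_{j=1}^n\big(|S_j|-1\big).
$$
For every $n\ge1$, the minimum size of an essential cover of $\{0,1\}^n$ is $\lceil n/2\rceil+1$.
\end{theorem}

\begin{proof}
Let $c_j:=|S_j|-1$, and define
$$
\beta(A):=2|A|-c\big(\supp(A)\big)\qquad\text{for }A\subseteq E .
$$
Choose $A$ with $\beta(A)$ maximal. The hyperplanes cover the grid, so $\beta(A)\ge2$ by Corollary \ref{avoid}. The inequality of the theorem will follow if we show that $A=E$.

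Suppose not. Then some point of the grid avoids the hyperplanes indexed by $A$. Fix the coordinates in $\supp(A)$ at their values at this point, and regard the other equations as equations in the remaining variables. For $A'\subseteq E\setminus A$ we have
$$
2|A'|-c\big(\supp(A')\setminus\supp(A)\big)=\beta(A\cup A')-\beta(A)\le0 .
$$
By Corollary \ref{avoid} the remaining coordinates can be chosen so that none of these equations holds. We obtain a point of the grid that is not covered, a contradiction.

For the cube this gives $|E|\ge\lceil n/2\rceil+1$. The matching upper bound is from \cite{LR}, and we recall a construction. For $n=2m$ take the hyperplanes
$$
x_{2i-1}=x_{2i}\quad(1\le i\le m),\qquad x_1+\cdots+x_{2m}=m .
$$
A point with $x_{2i-1}\ne x_{2i}$ for all $i$ lies on the last hyperplane and on no other. A point with exactly one equal pair has coordinate sum $m\pm1$, so it lies only on the hyperplane of that pair. Hence the cover is essential. For $n=2m-1\ge3$ substitute $x_1$ for $x_{2m}$; every pattern of equal and unequal pairs still occurs, so the same argument applies. For $n=1$ take $x_1=0$ and $x_1=1$.
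\end{proof}

For covers of the cube in which every hyperplane involves every variable, the lower bound $n/2+1$ was known, see \cite{IKV}.

\end{document}
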